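# Stability and logarithmic drift of the catenoid in two space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the catenoid, as a stationary timelike minimal hypersurface of $\mathbb R^{1+3}$, is asymptotically stable modulo translation for a codimension-one set of small compactly supported perturbations. No symmetry is assumed. In contrast with higher dimensions, the solution need not converge to a fixed translate or boost of the catenoid. Its neck drifts along a curve $(\mathfrak L+o(1))\,t/\log t$, where $2\pi\mathfrak L$ is, to leading order, the horizontal momentum of the data. This law comes from the interaction of the neck with its own late-time tail.

## 1. Introduction

This paper concerns timelike hypersurfaces $M\subset\mathbb R^{1+3}$ of vanishing mean curvature. Equivalently, the Cartesian coordinates solve the wave equation of the induced metric:
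$$\Box_M(t,x_1,x_2,z)=0.\tag{1.1}$$
The catenoid $\mathcal C=\{|x|=\cosh z\}$ gives the stationary solution $\mathbb R\times\mathcal C$. Its perturbations obey a quasilinear wave equation in two space dimensions, on a background with a trapped geodesic, a growing mode and three zero-energy resonances.

**Theorem 1.1** (Main theorem, rough version). *Every sufficiently small, smooth, compactly supported perturbation of the catenoid data can be corrected by a multiple of one fixed function so that the solution of (1.1) exists for all positive times. There is a curve $\xi(t)\in\mathbb R^2$ such that the translated slices $M_t-(\xi(t),0)$ converge uniformly to $\mathcal C$, and*
$$\xi(t)=(\mathfrak L+o(1))\frac{t}{\log t}.$$
*Up to higher-order terms, $2\pi\mathfrak L$ is the horizontal momentum of the data.*

The precise statement is Theorem 3.1.

**Remark 1.2** (The drift law). From far away, each end of $\mathcal C$ looks like the field $\log|x|$ of a point charge. Waves in two dimensions leave a $t^{-1}$ tail, so a moving charge feels its whole past. We show that the velocity $v=\xi'$ satisfies
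$$\int_0^t\frac{v'(t')}{1+t-t'}\,dt'=\mathcal E(t)$$
with $\mathcal E$ integrable, and deduce that $v\log t\to\int\mathcal E$.

**Remark 1.3** (Contrast with higher dimensions). For catenoids of dimension $n\ge3$, the perturbed solution converges to a fixed boosted and translated catenoid [LOS, OS, Ta]. When $\mathfrak L\ne0$, Theorem 1.1 shows that this is false for $n=2$. The velocity tends to zero, but the neck escapes to infinity.

**Remark 1.4** (Scope of the result). Codimension one is meant as in [LOS, OS] and corresponds to the single growing mode. As in [OS], we do not prove that the correction is unique or depends regularly on the data. We have not optimized the regularity assumption or the polynomial rates.

### 1.1. Related results

**1.1.1. Linear waves in two space dimensions.** Our starting point is the work of Gautam [Ga], who identified the tail $u^{-1/2}v^{-1/2}$ (in double null coordinates) for linear waves on small, stationary, radially symmetric perturbations of Minkowski space. That paper names the stability of steady states as a potential application. For compactly supported perturbations of the Laplacian, low-energy and local late-time expansions are given in [CD, CDY]. In their terminology, vertical translation of $\mathcal C$ is an s-resonance and the horizontal translations are p-resonances. A p-resonance makes the resolvent as singular as $(\lambda^2\log\lambda)^{-1}$, which is the linear counterpart of the drift above.

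**1.1.2. Stability of minimal surfaces.** The hyperplane is stable by [Br, Li]. The study of the catenoid began in [KL]. Donninger, Krieger, Szeftel and Wong [DKSW] proved codimension-one stability in $\mathbb R^{1+3}$ for perturbations that are rotationally symmetric and even in $z$. These symmetries remove the trapping and all three resonances. Stability without symmetry was proved by Lührmann, Oh and Shahshahani for $n\ge5$ [LOS], by Oh and Shahshahani for $n=3$ [OS], and by Tang for $n=4$ [Ta]. The scheme of [LOS, OS] requires the acceleration of the neck to be twice integrable. By Theorem 1.1, this fails for $n=2$.

**1.1.3. Methods.** We use modulation and shooting as in [DKSW, LOS]. The pairing of a growing top-order energy with decay estimates that lose derivatives goes back to [KP]. Comparison with the free equation is classical in scattering theory [Va]. The use of spacetime bounds for good derivatives comes from [Al], and local energy estimates along moving curves appear in [Ch]. The derivation of the equation of motion is in the spirit of [Di].

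### 1.2. Outline of the proof

| Notation | Meaning |
|---|---|
| $(\xi,h)$ | centre of the neck |
| $p=(\alpha,v)$ | radius and horizontal velocity of the neck |
| $w$ | perturbation near the neck |
| $f_\pm$, $e_\pm$ | the two ends, and the perturbations of their gradients |
| $W$, $\Gamma$ | field of a charge following the neck, and its non-instantaneous gradient |
| $F_\pm$, $S_\pm$ | what remains of $f_\pm$ after removing $W$, and its source |

**1.2.1. Away from the neck.** The parameters converge only logarithmically, so we never linearize globally. We treat the ends as solutions of the flat wave equation in inertial coordinates. The slowly decaying field $W$ is explicit. The source of the remainder gains a power of $t$ outside a ball of radius $t^{4\eta}$ around the neck (Section 5).

**1.2.2. Near the neck.** On time windows whose length is a small power of $t$, we linearize around a fixed boosted catenoid. The field arriving from the distant past is smooth, so time derivatives gain a power of $t$. This step uses only polynomial resolvent bounds, so trapping and resonances cost only derivatives. An elliptic estimate then bounds the perturbation by $|p'|$ with no loss (Section 6).

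**1.2.3. Closing the argument.** Evaluating the flat representation at the centre of the neck gives the equation in Remark 1.2. Inverting it gains a logarithm, which absorbs all errors of size $|p'|$ (Section 7). All losses of derivatives are recovered by interpolation with a top-order energy (Section 8).

## 2. Preliminaries

### 2.1. Notation and conventions for constants

Let $\Box=\partial_t^2-\Delta$ on $\mathbb R^{1+2}$. Its forward inverse $\Box^{-1}$ is convolution with $E=(2\pi)^{-1}(t^2-|x|^2)^{-1/2}\mathbf 1_{t>|x|}$. Put $u=t-|x|$ and $\bar\partial=\nabla+\frac{x}{|x|}\partial_t$. The *interior* is $\{|x|\le t/2\}$, and the *wave zone* is $\{|x|\ge t/2\}$.

Fix $\eta=10^{-4}$. The symbol $\partial^*$ stands for all derivatives up to some absolute order, which may drop by a bounded amount at each of the finitely many steps of the proof. The integer $N$ is much larger than this order. We write $t^{a+}$ for $t^{a+C/N}$ with $C$ absolute. All exponents of gain below are absolute, so they dominate these losses once $N$ is large. Implicit constants may depend on $N$ and on the support of the data, but not on the size of the data or on the bootstrap time.

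### 2.2. The catenoid and the Jacobi operator

With $r=\langle y\rangle=(1+y^2)^{1/2}$, parametrize $\mathcal C$ and its normal by
$$X=(r\cos\theta,r\sin\theta,\operatorname{arcsinh}y),\qquad \nu=r^{-1}(\cos\theta,\sin\theta,-y).$$
The metric is $dy^2+r^2d\theta^2$. On $\mathbb R\times\mathcal C$, the symbol $\partial$ denotes the time derivative, $\partial_y$ and $r^{-1}\partial_\theta$. Parity always refers to $y$.

For a normal graph $(s,X+\psi\nu)$, equation (1.1) is a quasilinear wave equation with linear part
$$P=\partial_s^2+H,\qquad H=-\Delta_{\mathcal C}-2r^{-4}.$$
We use the standard local theory for such equations [Hö, Ch. 6]. Smooth solutions propagate at finite speed, depend continuously on the data, and continue as long as their first and second derivatives stay small.

On the angular mode $e^{im\theta}$,
$$r^{1/2}Hr^{-1/2}=-\partial_y^2+V_m,\qquad V_m=(m^2-\tfrac14)r^{-2}-\tfrac54r^{-4}.$$
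The negative spectrum of $H$ is a simple eigenvalue $-\mu^2$, with a positive eigenfunction $Y\lesssim e^{-\mu|y|}$. For $m=0$ this is in [DKSW]. For $m\ne0$ we have $H\ge0$, because $r^{-1}$ is a positive solution when $|m|=1$.

In the variable $\varsigma=\operatorname{arcsinh}y$ we have $H=-r^{-2}(\partial_\varsigma^2+\partial_\theta^2+2\operatorname{sech}^2\varsigma)$, which can be solved explicitly. The solutions of $Hj=0$ that are $o(r^2)$ are spanned by:

- the even functions $\nu_1$, $\nu_2$ and $X\cdot\nu$;
- the odd function $\nu_3$;
- two odd functions that grow linearly.

### 2.3. Moving catenoids

Let $p=(\alpha,v)\in\mathbb R\times\mathbb R^2$ be near $p_*=(1,0)$. Let $A_v$ stretch the direction of $v$ by $(1-|v|^2)^{-1/2}$, and let $B_p=\alpha\operatorname{diag}(A_v^{-1},1)$. Consider the surfaces
$$\big(t,\ (\xi+v(t-t_1),h)+B_p(X+\psi\nu)\big).\tag{2.1}$$
For $\psi=0$ this is a dilated, boosted and translated catenoid. Its ends are
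$$z=h\pm c(x-\xi-v(t-t_1);p),\qquad c(x;p)=\alpha\operatorname{arccosh}(|A_vx|/\alpha).$$
The linearized equation for $\psi$ is $P\psi=0$, written in the coordinates $(t,y,\theta)$ by means of the rest time
$$s=\alpha^{-1}(1-|v|^2)^{1/2}(t-t_1)-v\cdot(X_1,X_2).$$

Let $\mathfrak a[\psi](t_1)$ be the flux through $\{t=t_1\}$ of the current $e^{-\mu s}Y\,\partial\psi-\psi\,\partial(e^{-\mu s}Y)$. When $p=p_*$, it equals $\langle\partial_t\psi+\mu\psi,Y\rangle$. On a fixed moving catenoid, the divergence theorem gives
$$\frac{d}{dt}\mathfrak a[\psi]=\mu_p\,\mathfrak a[\psi]+O\Big(\int e^{-\mu|y|/2}|P\psi|\Big),\qquad \mu_p=\mu\alpha^{-1}(1-|v|^2)^{1/2}.\tag{2.2}$$
In particular, $\mathfrak a$ vanishes on polynomially bounded solutions of $P\psi=0$.

### 2.4. The data and the modulation parameters

Fix a nonzero function $0\le Y_0\in C_c^\infty(\mathcal C)$. We consider normal graphs over $\mathcal C$ with data $(\phi_0+bY_0,\phi_1)$, where $(\phi_0,\phi_1)$ has size at most $\varepsilon$. Put
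$$t_0=\varepsilon^{-1/4},\qquad \delta=\varepsilon^{3/4}=t_0^{-3},$$
and assume $|b|\lesssim\delta t_0^{-3/4}$. Throughout the proof the data are posed at time $t_0$.

Solve backwards for one unit of time. Multiply the graph function by a cutoff that vanishes for $t\le t_0-1$ and equals $1$ for $t\ge t_0$. The resulting surface $M$ equals $\mathbb R\times\mathcal C$ for $t\le t_0-1$ and for $u\le t_0/2$. It solves (1.1) except in a bounded *initial layer*, where the error and its derivatives are $O(\delta t_0^{-3/4})$.

Suppose that $M_t$ is close to a translate of $\mathcal C$. Its *waist* is the closed curve on which its normal is horizontal. We define the parameters as follows:

- $(\xi(t),h(t))$ is the centroid of the waist, and $v=\xi'$.
- $\alpha(t)$ is chosen so that the waist of $B_p\mathcal C$ has the same length as that of $M_t$.

Define $w$ by
$$M_t=(\xi,h)+B_p(X+w\nu).$$
For fixed $t_1$, let $\psi^{t_1}$ be the function representing $M$ in (2.1) with the parameters frozen at time $t_1$. Let $a(t_1)$ be the value of $\mathfrak a$ at time $t_1$ on $\psi^{t_1}$, cut off smoothly at $r\sim t_1^{4\eta}$.

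We also use a simpler gauge. Let $\bar\xi$ be the convolution of $\xi$ with a bump function of integral one supported in $(0,1)$, and let $\bar v=\bar\xi'$. Write
$$M_t=(\bar\xi,0)+X+\bar\phi\,\nu,\qquad \Phi=(r^{-1}\bar\phi,\partial\bar\phi).$$

### 2.5. The decomposition of the ends

Put $\rho=\langle x-\xi(t)\rangle$. Over $|x-\xi|\ge2$, the surface consists of two graphs $z=f_\pm(t,x)$. With $Q(f,f')=\partial^af\,\partial_af'$, they solve
$$\Box f=\mathcal N(f):=-\frac{\partial^af\,\partial^bf\,\partial_a\partial_bf}{1+Q(f,f)}.\tag{2.3}$$
For a function $G(x;p)$, let $\partial^\natural G=(-v\cdot\nabla G,\nabla G)$, evaluated at $(x-\xi(t);p(t))$. This is the spacetime gradient with the parameters frozen. Define
$$e_\pm=\partial f_\pm\mp\partial^\natural c,\qquad \phi_\pm=f_\pm\mp c(x;p_*).$$
We use $e_\pm$ in the part of the interior where $|x-\xi|\ge4$, and $\phi_\pm$ in the wave zone. We often drop the subscript $\pm$.

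Fix a smooth radial function $\omega$ of integral one, supported in the unit disc. Fix radial cutoffs $\chi$ and $\chi_0$. The first vanishes for $|x|\le3$ and equals $1$ for $|x|\ge4$. The second equals $1$ for $|x|\le1$ and vanishes for $|x|\ge2$. Put
$$V(x;p)=\alpha\log|A_vx|,\qquad J=-2\pi\alpha(1-|v|^2)^{1/2}\,\omega(x-\xi(t)).$$
Let $W$ solve $\Box W=J$, with $W=W_*:=\omega*\log|x|$ for $t\le t_0-1$. For a uniformly moving charge, the corresponding field is $\omega*V$. The *self-field* is
$$\Gamma=\partial W-\partial^\natural(\omega*V).$$

The function $g(x;p)=\chi c-\omega*V-\alpha\log(2/\alpha)$ and its $p$-derivatives satisfy $|\nabla^jg|\lesssim\langle x\rangle^{-2-j}$. With $\zeta=\chi_0(6x/t)$, set $\tilde g=\zeta\,g(x-\xi;p)+(1-\zeta)\,g(x;p_*)$. Define $F_\pm$ and $S_\pm$ by
$$h+\chi(x-\xi)(f_\pm-h)=\pm(W+\tilde g+\log2)+F_\pm,\qquad S_\pm=\Box F_\pm.\tag{2.4}$$
Then $F_\pm$ vanishes for $t\le t_0-1$ and for $u\le t_0/2$, so $F_\pm=\Box^{-1}S_\pm$. We split the source as
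$$S^{\rm near}=\chi_0\big(t^{-4\eta}(x-\xi)\big)S,\qquad S^{\rm far}=S-S^{\rm near}.$$

In the wave zone, $\phi_\pm=\pm(W-W_*)+F_\pm$. When $|p-p_*|\le\delta$, differentiating (2.4) gives
$$e_\pm=\pm\Gamma+\partial F_\pm+O(\rho^{-2}|p'|+\delta t^{-3}),\tag{2.5}$$
$$(h',0,0)=\pm\Gamma+\partial F_\pm+O(|p'|)\qquad\text{for }|x-\xi|\le3.\tag{2.6}$$

## 3. Precise statement of the main result

**Theorem 3.1** (Main theorem, precise version). *There is an integer $N$ such that for every $R_0$ there is $\varepsilon_0>0$ with the following property. Let $\phi_0,\phi_1\in C^\infty(\mathcal C)$ be supported in $\{|y|\le R_0\}$, with*
$$\|\phi_0\|_{H^{N+2}}+\|\phi_1\|_{H^{N+1}}\le\varepsilon\le\varepsilon_0.$$
*Then there is $b=O(\varepsilon)$ such that the solution of (1.1) with data $(\phi_0+bY_0,\phi_1)$ at $t=0$ is smooth, timelike and embedded for all $t\ge0$. Its slices have the form $M_t=(\xi(t),0)+X+\phi\,\nu$, where*
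$$\sup_{\mathcal C}|\partial^{\le2}\phi(t)|+|\xi'(t)|\lesssim\frac{\varepsilon^{3/4}}{\log(2+t)}.\tag{3.1}$$
*Moreover, the limit $\mathfrak L=\lim_{t\to\infty}\xi'(t)\log t$ exists, and*
$$\mathfrak L=\frac1{2\pi}\int_{\mathcal C}\phi_1\,(\nu_1,\nu_2)\,dA+O(\varepsilon^{3/2}).\tag{3.2}$$

### 3.1. The bootstrap assumptions

Let $I_\tau=[\tau/2,\tau]$. Let $\|\cdot\|_\tau$ be the $L^2$ norm over $t\in I_\tau$ and over the spatial domain of the function, if there is one. In Sections 5–8 we assume that $M$ exists up to a time $T\ge t_0$, and that for $2\le\tau\le T$:
$$\|\Phi\|_{C^1(\{t\le T\})}\le\delta^{1/2},\qquad \|\Phi\|_{H^N(\{\tau-1\le t\le\tau,\ |y|\le2t\})}\le\tau^3,\tag{B0}$$
$$\|p'\|_\tau\le\delta\tau^{-1/2}(\log\tau)^{-2},\qquad |p(\tau)-p_*|\le\delta/\log\tau,\tag{B1}$$
$$\|\rho^{1/2}S_\pm\|_\tau+\|h'\|_\tau+\|\mathbf 1_{r\le8}\,w\|_\tau\le\delta\tau^{-1/2},\tag{B2}$$
$$\|\rho^{1/2}S^{\rm far}_\pm\|_\tau\le\delta\tau^{-1/2-\eta},\tag{B3}$$
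$$|a(t)|\le\delta t^{-3/4}\qquad(t_0\le t\le T).\tag{B4}$$
We will improve (B0)–(B3) by a factor $1/2$. Assumption (B4) is arranged by the choice of $b$.

**Lemma 3.2** (Recovery of derivatives). *Suppose that one of $p',h',w,e,S,S^{\rm far}$ satisfies a bound $\delta\tau^{-\beta}$, with $\beta\le10$, in an $L^2$ norm on $I_\tau$ with a fixed power weight. Then its $\partial^*$-derivatives satisfy the bound $\delta\tau^{-\beta+}$.*

*Proof.* By (B0) and interpolation, $\|\Phi\|_{C^{1+j}}\lesssim t^{4j/N}$ for $j\le N-4$. The listed quantities arise from $\Phi$ by composition, inversion, integration over the waist and a fixed number of differentiations. By the chain rule, their derivatives of order at most $N-10$ are $O(t^C)$, with $C$ independent of $N$. Interpolate between this bound and the assumed one, using $\delta\gtrsim\tau^{-3}$. ∎

## 4. Linear estimates

**Lemma 4.1** (Free waves along a timelike curve). *Let $|\xi'|\le1/10$, and let $\sigma\ge2$. Let $S$ be supported in $\{\sigma/4\le t\le\sigma,\ |x|\le t\}$, and put $F=\Box^{-1}S$. Then, for $R,U\ge1$,*
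$$\sup_t\|\partial F\|_{L^2}+R^{-1/2}\|\partial F\|_{L^2(\rho\le R)}+U^{-1/2}\|\bar\partial F\|_{L^2(u\le U)}\lesssim(\log\sigma)^C\|\rho^{1/2}S\|_{L^2},\tag{4.1}$$
$$\|\partial F\|_{L^2(\rho\le2)}\lesssim\|\rho^{3/2}S\|_{L^2},\tag{4.2}$$
$$|\partial^jF|\lesssim t^{-1/2}u^{-1/2-j}\,\sigma\|\rho^{1/2}S\|_{L^2}\qquad\text{if }u\ge10\sigma.\tag{4.3}$$

*Proof.* The kernel of $e^{it|\nabla|}$ is $O(t^{-2})$ for $|x|\le|t|/2$. Restrict $e^{i(t-t')|\nabla|}$ to the discs of radius $R$ about $\xi(t')$ and $\xi(t)$. The resulting operator has norm $\lesssim\min(1,R^2|t-t'|^{-2})$. Schur's test and $TT^*$ show that a free wave has $\|\partial F\|^2_{L^2(\rho\le R)}$ bounded by $CR$ times its energy. By duality and summation over dyadic $R$, this bounds the first term of (4.1).

For the second term, split the Duhamel region $\{t'<t\le\sigma\}$ into $O(\log\sigma)$ families of dyadic squares and a diagonal strip of unit width. On the squares, and for $t\ge\sigma$, compose the two estimates just proved. On the strip, use the energy inequality. The third term follows from the energy identity on outgoing cones, whose error term is $\iint|S\,\partial_tF|$.

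If $S$ is supported in $\rho\le R$, the energy inequality and the bound on $\partial E$ inside the cone give
$$\|\partial F(t)\|_{L^2(\rho\le2)}\lesssim\int_{t-10R}^t\|S(t')\|_{L^2}\,dt'+\int_{-\infty}^{t-10R}\frac{R\,\|S(t')\|_{L^2}}{(t-t')^2}\,dt'.$$
Young's inequality and summation over dyadic $R$ yield (4.2). For (4.3), differentiate $E$ and use $\|S\|_{L^1}\lesssim\sigma\|\rho^{1/2}S\|_{L^2}$. ∎

If $Z=Z^a\partial_a$ is a boost or a rotation, then $|Z^a|\lesssim\sigma$ on the support of $S$. Moreover,
$$ZF=\partial_a\Box^{-1}(Z^aS),\qquad |\bar\partial F|\lesssim t^{-1}\Big(\sum_Z|ZF|+u|\partial F|\Big).\tag{4.4}$$

**Lemma 4.2** (Integrated decay for time derivatives on the catenoid). *There is an integer $k_1$ with the following property. Let $\Psi$ be a smooth function on a moving catenoid, with compact support in $\{t\le t_1\}$. Then, with norms over $\{t\le t_1\}$,*
$$\|r^{-3/4}\partial^{\le j}\partial_t^{k_1}\Psi\|_{L^2}\lesssim_j\|r^{3/4}\partial^{\le j+3k_1}P\Psi\|_{L^2}+|\mathfrak a[\Psi](t_1)|.$$

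*Proof.* *Step 1: A resolvent bound.* We claim that, for $\lambda>0$ and uniformly in the angular mode,
$$\|r^{-3/4}(H-\lambda^2\mp i0)^{-1}r^{-3/4}\|\lesssim(\lambda+\lambda^{-1})^C.\tag{4.5}$$
The limits exist on each mode because $V_m\in L^1(\mathbb R)$.

For $|m|\le1$, the kernel is a product of Jost solutions divided by a Wronskian of modulus at least $2\lambda$. For any solution $U$, the logarithmic derivative of $|U'|^2+(\lambda^2+r^{-2})|U|^2$ is $O(\min(r^{-1},\lambda^{-1}r^{-2}))$. The Jost solutions are therefore $O((\lambda+\lambda^{-1})^C)$, which gives (4.5).

For $|m|\ge2$, let $(-\partial_y^2+V_m-z)U=G$, with $\operatorname{Re}z=\lambda^2$ and $0<|\operatorname{Im}z|\le1$. Put $n(y)=\int_0^yr^{-3/2}$. Multiplying by $2n\bar U'+n'\bar U$ gives
$$\int2n'|U'|^2+(-nV_m'-\tfrac12n''')|U|^2\lesssim\int|G|(|U|+|U'|)+|\operatorname{Im}z|\,\|U\|\,\|U'\|.$$
Here
$$-nV_m'\ge\tfrac58m^2ny\,r^{-4}\ge\tfrac52y^2r^{-11/2},\qquad -\tfrac12n'''=r^{-11/2}\big(\tfrac34-\tfrac{15}8y^2\big).$$
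So the coefficient of $|U|^2$ is $\gtrsim m^2y^2r^{-5}+r^{-3}$.

Since $V_m>0$, we have $|\operatorname{Im}z|\,\|U\|^2\le|\langle G,U\rangle|$ and $\|U'\|^2\le|z|\,\|U\|^2+|\langle G,U\rangle|$. The last term in the multiplier inequality is thus $\lesssim\langle\lambda\rangle|\langle G,U\rangle|$. Next, multiplying the equation by $y^2r^{-7/2}\bar U$ controls $\lambda^2\int y^2r^{-7/2}|U|^2$ by the quantities already estimated. Altogether,
$$\|r^{-3/4}U'\|^2+\min(1,\lambda^2)\|r^{-3/4}U\|^2\lesssim\langle\lambda\rangle\int|G|(|U|+|U'|),$$
and (4.5) follows.

*Step 2: Conclusion.* Extend $P\Psi$ by reflection to a source supported in $t\le t_1+1$. Add a multiple of a fixed bump in $t_1+1<t<t_1+2$, chosen so that the forward solution has $\mathfrak a=0$ afterwards. By (2.2), this multiple is bounded by the right side of the lemma.

The forward solution extends $\Psi$. Its $Y$-component is bounded, so by energy conservation its time derivatives are bounded in $L^2$. Away from $\lambda=0$, its Fourier transform in $s$ is the limiting resolvent applied to the transform of the source. For $k_1$ large, (4.5) and Plancherel's theorem then estimate $\partial_s^{k_1-1}\Psi$ up to a bounded polynomial in $s$. One more derivative removes this polynomial. Spatial derivatives follow by elliptic regularity. ∎

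**Lemma 4.3** (Elliptic estimate). *Let $U\in C_c^\infty(\mathcal C)$. Suppose either that $U$ is even and $\beta=3/2$, or that $U$ is odd and $\beta=3/4$. Then there is $j\in\operatorname{span}(\nu_1,\nu_2,\nu_3,X\cdot\nu)$ such that*
$$\sum_{i\le2}\|r^{i-1-\beta}\nabla^i(U-j)\|_{L^2}\lesssim\|r^{1-\beta}HU\|_{L^2}.$$

*Proof.* For $\beta\notin\mathbb Z$, the operator $\partial_\varsigma^2+\partial_\theta^2$ is Fredholm from $r^\beta H^2$ to $r^\beta L^2$ on the cylinder [LM]. The potential is a compact perturbation. The estimate therefore holds modulo the kernel, which was listed in Section 2.2. ∎

## 5. Estimates away from the neck

### 5.1. The self-field

For $t>|x|$, put $\Sigma=(t^2-|x|^2)^{1/2}$ and $t_v=(1-|v|^2)^{-1/2}(t-v\cdot x)$. Define
$$\Pi_+=-\alpha\operatorname{artanh}(\Sigma/t_v),\qquad \Pi_-=\alpha\log(t_v+\Sigma).$$
For $0<t\le|x|$, put $\Pi_+=0$ and $\Pi_-=V(x-vt;p)$. Then $\Pi_++\Pi_-=V(x-vt;p)$ for all $t>0$. Integrating $E$ in the rest frame shows that
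$$\Pi_+=\Box^{-1}\big(-2\pi\alpha(1-|v|^2)^{1/2}\,\mathbf 1_{t>0}\,\delta_{x=vt}\big).$$
Let $G=\partial\partial_p\Pi_-$. This is a $3\times3$ matrix, homogeneous of degree $-1$ in $(t,x)$.

**Lemma 5.1** (Representation and decay of the self-field). *We have*
$$\Gamma(t,x)=-\int_0^t(\omega*G)\big(t-t',x-\xi(t');p(t')\big)\,p'(t')\,dt'.\tag{5.1}$$
*In the interior,*
$$|\Gamma|\lesssim\frac{\delta(t\rho)^{-1/2}}{\log t},\qquad|\partial^*\Gamma|\lesssim\delta\rho^{-1/2}t^{-1/2+},\qquad\big\|\sup_x|\partial^*\Gamma|\big\|_\tau\lesssim\delta\tau^{-1/2+}.\tag{5.2}$$
*In the wave zone, $\tilde W=W-W_*$ satisfies*
$$|\partial\tilde W|\lesssim\frac{\delta(tu)^{-1/2}}{\log u},\qquad|\partial^*\partial\tilde W|+\frac tu|\bar\partial\partial^*\tilde W|\lesssim\delta t^{-1/2}u^{-1/2+}.\tag{5.3}$$

*Proof.* *Step 1: The formula.* Consider the charge that follows the neck until time $t'$ and then moves uniformly. Differentiate its source in $t'$. Since $\xi'=v$, only the variation of $p$ contributes. Hence
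$$\tilde W=\int_0^t(\omega*\partial_p\Pi_+)\big(t-t',x-\xi(t');p(t')\big)\,p'(t')\,dt'.\tag{5.4}$$
Take the gradient and substitute $\Pi_+=V(x-vt;p)-\Pi_-$. The contribution of $V$ is an exact $t'$-derivative, and it integrates to $\partial^\natural(\omega*V)-\partial W_*$. This proves (5.1).

*Step 2: The interior.* We have $|G|\lesssim E+(t+|x|)^{-1}$. So $\omega*G$ and its derivatives in $x$ and $p$ are bounded by a multiple of
$$\kappa(t,x)=\langle t+|x|\rangle^{-1/2}\langle t-|x|\rangle^{-1/2}.$$
The function $t'\mapsto t-t'-|x-\xi(t')|$ has slope close to $-1$. For an interval $I\subset(-\infty,t]$ of length at most $\sigma$, it follows that
$$\int_I\kappa(t-t',x-\xi(t'))^2\,dt'\lesssim\rho^{-1}\log(2+\sigma).\tag{5.5}$$

We split (5.1) into three ranges.

- For $t'\le\sqrt t$, the kernel is $G(t,x;p(t'))+O(t^{-3/2})$. The main term integrates to $\partial\Pi_-(t,x;p(\sqrt t))-\partial\Pi_-(t,x;p_*)$, which is $O(\delta/(t\log t))$.
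- For $\sqrt t\le t'\le t/10$, the kernel is $O(1/t)$, and $\int|p'|\lesssim\delta/\log t$ by (B1).
- For $t'\ge t/10$, we use Cauchy–Schwarz, (B1) and (5.5).

This proves the first bound in (5.2). For derivatives, use $t-t'$ as the variable of integration. Every derivative then falls on $\omega$, $p$ or $p'$, and Lemma 3.2 gives the second bound.

For the third bound, fix a dyadic range $\rho\sim R$. The times $t'\le t/10$ contribute $O(\delta t^{-1+})$. Among the other times, those with $t-t'\le10R$ contribute at most $R^{-1/2+}\|\partial^*p'\|_{L^2}$, with the norm taken over those times. The rest contribute at most the convolution of $|\partial^*p'|$ with $\langle t\rangle^{-1}$. Take $L^2$ norms in $t$ and sum over $R$.

*Step 3: The wave zone.* Only times $t'\le2u$ contribute to (5.4). At the relevant points, $\partial_p\Pi_+$ is $\Sigma$ times a smooth function homogeneous of degree $-1$. Also $\Sigma^2\lesssim tu$ and $\bar\partial(\Sigma^2)=O(u)$. So the kernel of $\partial\tilde W$ is $O(\kappa)$, and that of $\bar\partial\tilde W$ is $O(\kappa u/t)$. Now repeat Step 2, splitting at $\sqrt u$ and $u/10$. ∎

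### 5.2. The remainder

Use a smooth dyadic partition of unity to write $S=\sum_\sigma S_\sigma$, with $S_\sigma$ supported in $\sigma/4\le t\le\sigma$. Put $F_\sigma=\Box^{-1}S^{\rm far}_\sigma$ and
$$\mathsf A=\delta\rho^{-1/2}u^{-2/5},\qquad\mathsf B=\sum_{\sigma\ge u/10}|\partial^{\le1}\partial F_\sigma|,\qquad\bar{\mathsf B}=\sum_{\sigma\ge u/10}|\bar\partial\partial^{\le1}F_\sigma|.$$

**Proposition 5.2** (Estimates for the ends). *In the interior, $|\partial^{\le1}e|\lesssim\mathsf A+\mathsf B$, and*
$$\|\rho^{-1}\partial^*e\|_\tau+\|\rho^{-1/2}\partial^*(e_++e_-)\|_\tau+\big\|\sup_x\rho^{-1/2}|\partial^*e|\big\|_\tau\lesssim\delta\tau^{-1/2+},\tag{5.6}$$
$$\|\rho^{-1/2}\partial^*\partial\Box^{-1}S^{\rm far}\|_\tau+\|\rho^{-1/2}\mathsf B\|_\tau\lesssim\delta\tau^{-1/2-\eta+}.\tag{5.7}$$
*In the wave zone,*
$$|\partial^{\le1}\partial\phi_\pm|\lesssim\mathsf A+\mathsf B,\qquad|\bar\partial\partial^{\le1}\phi_\pm|\lesssim(u/t)\mathsf A+\bar{\mathsf B}.$$
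*Finally,*
$$\mathsf B\lesssim\delta t^{-1/2}u^{-\eta+},\qquad\|\mathsf B(t)\|_{L^2(u\ge U)}\lesssim\delta U^{-1/2-\eta+},\qquad\|\mathbf 1_{u\sim U}\bar{\mathsf B}\|_\tau\lesssim\delta U^{1/2}(U\tau)^{-1/4-\eta/2+}.\tag{5.8}$$

*Proof.* *Step 1: Old sources.* By (4.3) and (B2), the pieces $S_\sigma$ with $\sigma\le u/10$ contribute $O(\delta t^{-1/2}u^{-1+})$ to $\partial^*\partial F$. For $S^{\rm far}$ there is an extra factor $u^{-\eta}$. By (4.4), good derivatives gain $u/t$. Apply (4.1) to the other pieces, and use (2.5) and (5.2). This gives (5.6) and (5.7), since $\Gamma$ cancels in $e_++e_-$.

*Step 2: Sources near the neck.* The field of $S^{\rm near}_\sigma$ vanishes unless $\sigma\lesssim u$, so only $\sigma\sim u$ remains. Put the derivatives on the source, and cover its support by $O(\sigma^{8\eta})$ unit discs moving with $\xi$. Cauchy–Schwarz and (5.5) give the bound $\delta\rho^{-1/2}u^{-1/2+10\eta+}\lesssim\mathsf A$. Good derivatives again gain $u/t$, by (4.4). Together with Lemma 5.1, this proves the pointwise bounds for $e$ and $\phi_\pm$.

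*Step 3: Proof of (5.8).* By (4.1) and (B3),
$$\|\partial^*\partial F_\sigma(t)\|_{L^2}\lesssim\delta\sigma^{-1/2-\eta+}.$$
By (4.4), the same holds after applying $\sigma^{-1}\partial_\theta$. In the wave zone, use the Sobolev inequality at radial scale $1$ and angular scale $\sigma^{-1}$. It gives $|\partial^{\le1}\partial F_\sigma|\lesssim\delta t^{-1/2}\sigma^{-\eta+}$. In the interior $\sigma\sim t$, and the ordinary Sobolev inequality gives the same bound. Summing over $\sigma$ proves the first two estimates.

For the third, (4.1) and (4.4) show that when $\sigma\gtrsim U$,
$$\|\mathbf 1_{u\sim U}\bar\partial\partial^{\le1}F_\sigma\|_\tau\lesssim\min(U^{1/2},\sigma\tau^{-1/2})\,\delta\sigma^{-1/2-\eta+}.$$
The sum is dominated by $\sigma\sim(U\tau)^{1/2}$. ∎

**Proposition 5.3** (Improved estimate for the source). *For $6\le R\le\tau^{4\eta}$,*
$$\|\mathbf 1_{\rho\ge R}\,\rho^{1/2}S\|_\tau\lesssim\delta R^{-1/2}\tau^{-1/2+}.$$
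*In particular, (B3) improves.*

*Proof.* The error in the initial layer satisfies this bound, so we ignore it.

*Step 1: The interior.* For $\rho\ge6$ we have $S=\mathcal N(f)\mp\Box\tilde g$. With frozen parameters, $\Box g=\mathcal N(c)$ there. Since $\nabla^jc=O(\rho^{-j})$ for $j\ge1$, subtraction gives
$$|S|\lesssim\rho^{-2}(|\partial e|+|p''|+|p'|^2)+\rho^{-3}(|e|+|p'|)+\rho^{-1}|\partial^{\le1}e|^2+|\partial^{\le1}e|^3+\delta t^{-4}.\tag{5.9}$$
The terms with $\rho^{-2}$ or $\rho^{-3}$ obey the claimed bound by (5.6) and (B1). The last term is harmless.

For the quadratic term we use
$$|\partial^{\le1}e|^2\lesssim\mathsf A\,|\partial^{\le1}e|+\mathsf B^2.\tag{5.10}$$
By (5.6)–(5.8), it contributes $O(\delta\tau^{-9/10+})$. For the cubic term,
$$\|\rho^{1/2}\mathsf A^3\|_\tau\lesssim\delta\tau^{-7/10+},\qquad\|\rho^{1/2}\mathsf B^3\|_\tau\lesssim\delta\tau^{-1/2-3\eta+}.$$

*Step 2: The wave zone.* Here $S=\mathcal N(\pm c+\phi_\pm)-\mathcal N(\pm c)$, with $c=c(x;p_*)$. Up to $O(t^{-2}|\partial^{\le1}\partial\phi_\pm|)$, the numerator in (2.3) changes by $(\partial^a\phi_\pm\pm2\partial^ac)\,Q(\phi_\pm,\partial_a\phi_\pm)$. The null form $Q$ contains a good derivative, so
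$$|S|\lesssim(t^{-1}+\mathsf A+\mathsf B)^2\Big(\frac ut\mathsf A+\bar{\mathsf B}\Big)+t^{-2}(\mathsf A+\mathsf B).$$
On $u\sim U$, by (5.8), the term with $\bar{\mathsf B}$ contributes at most
$$\tau^{1/2}\cdot\tau^{-1}U^{-2\eta}\cdot\delta U^{1/2}(U\tau)^{-1/4-\eta/2+}\lesssim\delta\tau^{-1/2-3\eta+}.$$
Also $\|\mathbf 1_{u\sim U}(t^{-1}+\mathsf A+\mathsf B)^2\|_\tau\lesssim U^{-3/10}$. Hence the other terms contribute at most $\delta\tau^{-1}U^{3/10}\lesssim\delta\tau^{-7/10}$. Sum over dyadic $U$. ∎

## 6. Estimates near the neck

### 6.1. Linearization on short windows

Fix $\tau\in[t_0,T]$, and put $\ell=\tau^{4\eta}$ and $L=\ell^{10}$. With spatial $L^2$ norms, define
$$\mathsf m(t)=|\partial^*p'|+|\partial^*h'|+\|\mathbf 1_{r\le8}\partial^*w\|+\|\rho^{1/2}\partial^*S\|+\|\rho^{-1}\partial^*e\|+\|\rho^{-1/2}\partial^*(e_++e_-)\|.$$
By (B1), (B2) and (5.6), its $L^2$ norm on $[\tau/4,\tau]$ is $O(\delta\tau^{-1/2+})$.

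For $t_1\in I_\tau$, the *window* is $\{t_1-4L\le t\le t_1,\ r\le10\ell\}$. Let $\Theta$ be the supremum of $\mathsf m$ over its time interval. We cover the times in $I_\tau$ after $t_0-1$ by the windows with $t_1=\max(t_0,\tau-iL)$. By the Sobolev inequality in time, $\sum\Theta^2\lesssim\delta^2\tau^{-1+}$.

Integrating $e$ outwards from the neck gives $|\partial^*w|\lesssim\ell^3\mathsf m$ on the window. The deviation of the parameters from their frozen values is
$$\Delta(t)=\big(\xi(t)-\xi(t_1)-v(t_1)(t-t_1),\ h(t)-h(t_1),\ p(t)-p(t_1)\big).$$
It is $O(L^2\Theta)$. Hence $\psi=\psi^{t_1}$ satisfies $|\partial^*\psi|\lesssim L^3\Theta\ll1$.

We write $\mathcal Q$ for any term that is bounded, with its $\partial^*$-derivatives, by a multiple of $L^{10}\Theta^2+\tau^{-10}$. In the initial layer we also allow the error $\delta t_0^{-3/4}$. The $L^2$ norms of $\ell^{10}\mathcal Q$, square-summed over the windows, are $O(\delta\tau^{-2/3})$.

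Taylor's formula gives the following relations on a window:
$$P\psi=\mathcal Q,\qquad\psi=w+\Delta\cdot\mathbf j+\mathcal Q,\tag{6.1}$$
$$f_\pm=h\pm c(x-\xi;p)+\alpha w/\nu_3+\mathcal Q\qquad(r\ge2).\tag{6.2}$$
Likewise, $f_\pm$ differs from the end of the frozen catenoid by $\alpha\psi/\nu_3+\mathcal Q$. The components of $\mathbf j$ are the normal variations of the slice with respect to the parameters:

- For $\xi$, they are even and $O(r^{-1})$.
- For $p$, they are even and $O(\log2r)$, with gradient $O(r^{-1})$.
- For $h$, the component is $\nu_3/\alpha$, with gradient $O(r^{-3})$.

By the definition of the parameters, $\Delta(t)$ is, up to $\mathcal Q$, a fixed linear functional of $\psi(t)$ and $\partial_t\psi(t)$ near the waist.

Differentiating (6.2) and writing $e=(e_0,e_x)$, we get
$$e_x=\nabla(\alpha w/\nu_3)+\mathcal Q,\qquad e_0+v\cdot e_x=h'\pm p'\cdot\partial_pc+\alpha\,\partial_tw/\nu_3+\mathcal Q.\tag{6.3}$$
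Let $w_{\rm ev}$ and $w_{\rm odd}$ be the even and odd parts of $w$. Hardy's inequality now gives, on $r\le10\ell$,
$$\|r^{-2}\partial^*w\|+\|r^{-1}\nabla w\|+\|r^{-3/2}w_{\rm odd}\|+\|r^{-1/2}\nabla w_{\rm odd}\|\lesssim\mathsf m+\ell\,|\mathcal Q|.\tag{6.4}$$

**Lemma 6.1** (Equation for the unstable mode). *For $t\ge t_0$, we have $a'=\mu_pa+\mathcal Q$.*

*Proof.* Use the window ending at $t_1$, and let $t\to t_1$. The catenoids frozen at $t$ and at $t_1$ have parameters that differ by $O(\mathsf m|t-t_1|)$. To first order in $t-t_1$, therefore, $\psi^t=\psi^{t_1}-j+(t-t_1)\mathcal Q$. Here $j$ is a polynomially bounded solution of $Pj=0$, so $\mathfrak a[j]=0$. Changing the parameters in the functional $\mathfrak a$ also costs $(t-t_1)\mathcal Q$. The cutoff costs $O(e^{-\mu\ell/4})$. Now apply (2.2) and (6.1). ∎

Solve this equation backwards from time $\tau$ and use (B4). Summing over the windows gives
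$$\sum a(t_1)^2\lesssim\delta^2\tau^{-4/3}.\tag{6.5}$$

### 6.2. Improved decay for time derivatives

Let $\mathbf q(t)=(\partial^{\le10}p',\ \partial^{\le10}h',\ \mathbf 1_{r\le\ell/2}\,r^{-2}\partial^{\le10}w)$, with the last component measured in $L^2$.

**Proposition 6.2** (A gain for time derivatives). *There is an absolute constant $\gamma>0$ such that*
$$\|\partial_t\mathbf q\|_\tau\lesssim\delta\tau^{-1/2-20\gamma}.$$

*Proof.* All norms in Steps 2 and 3 are taken over $t_1-4L\le t\le t_1$ and then square-summed over the windows.

*Step 1: A comparison function.* Identify the ends of the frozen catenoid with subsets of $\mathbb R^{1+2}$ by vertical projection. Its time derivative $\partial_t$ becomes $\mathcal T=\partial_t+v(t_1)\cdot\nabla$. Since $\Delta''=O(\mathsf m)$, for $i\ge2$ we have
$$\mathcal T^iJ=O(\mathsf m)+\mathcal Q,\qquad\mathcal T^i\tilde g=O(\rho^{-2}\mathsf m)+\mathcal Q,\qquad\mathcal T^i\psi=O(\ell^3\mathsf m)+\mathcal Q.\tag{6.6}$$

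Let $k=10^4$. Let $\vartheta(t)$ increase, at scale $L$, from $0$ at $t_1-2L$ to $1$ at $t_1-L$. Put $\Xi_\pm=\pm J+S_\pm^{\rm near}$ and
$$U_\pm=\Box^{-1}(\vartheta\mathcal T^k\Xi_\pm),\qquad \mathcal I_\pm=\vartheta\mathcal T^k(\pm W+F_\pm)-U_\pm.$$
Let $\chi_1(y)$ vanish for $r\le5$ and equal $1$ for $r\ge6$. Let $\chi_2(y)$ equal $1$ for $r\le\ell$ and vanish for $r\ge2\ell$. On the whole frozen catenoid, for $t\le t_1$, define
$$\Psi=(1-\chi_1)\,\vartheta\mathcal T^k\psi+\chi_1\alpha^{-1}\nu_3\big(U_\pm\pm\vartheta\chi_2\mathcal T^k\tilde g\big).$$
By (2.4),
$$\Psi=\vartheta\mathcal T^k\psi-\chi_1\alpha^{-1}\nu_3\,\mathcal I_\pm+\mathcal Q\qquad(r\le\ell).\tag{6.7}$$

*Step 2: The incoming field is small.* We claim that
$$\|\mathbf 1_{r\le\ell}\,r^{-1/2}\partial^*\mathcal I\|\lesssim\delta\tau^{-1/2-\eta+}.\tag{6.8}$$
The contribution of $S^{\rm far}$ is covered by (5.7). Let $\vartheta_1$ increase from $0$ at $t_1-4L$ to $1$ at $t_1-3L$.

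The source $(1-\vartheta_1)\Xi$ lies well inside the past cone of each point with $r\le\ell$ and $\vartheta\neq0$, at time distance at least $L$. Put $\mathcal T^k$ on $E$. The contribution is then $O(L^{-k}\ell^2)$, which is a $\mathcal Q$ term.

What remains is $[\vartheta,\Box^{-1}]\mathcal T\,\Xi'$, with $\Xi'=\mathcal T^{k-1}(\vartheta_1\Xi)$. By (6.6), and since $L^{2-k}\le\tau^{-10}$, we have $\|\partial^*\Xi'\|\lesssim\delta\tau^{-1/2+}$. The commutator has kernel $(\vartheta(t)-\vartheta(t'))E(t-t',x-x')$. Split it smoothly at $t-t'\sim10\ell$.

- The near part is bounded by a convolution kernel with $L^1$ norm $O(\ell^3/L)$.
- The far part is smooth. After integrating $\mathcal T$ by parts, it is $O(L^{-1}(t-t')^{-1})$.

Schur's test gives the factor $\ell^3L^{-1}\log L$. Derivatives of the commutator are treated in the same way. This proves (6.8).

*Step 3: $\Psi$ is an approximate solution.* Since $H\nu_3=0$, on the ends we have
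$$P(\nu_3U)=\alpha^2\nu_3\Box U+O(r^{-2})\partial^2U+O(r^{-3})\partial U.$$
On $r\le\ell/2$ we have $S^{\rm far}=0$, so $\Box\mathcal I=[\Box,\vartheta]\mathcal T^k(\pm W+F)$. By (2.4), (6.1), (6.6) and (6.7),
$$|\partial^*P\Psi|\lesssim L^{-1}\ell^3\mathsf m+r^{-2}|\partial^*\mathcal I|+|\mathcal Q|\qquad(r\le\ell/2).$$
On $r\ge\ell/2$, the definition of $\Psi$ gives
$$|\partial^*P\Psi|\lesssim|\partial^*S^{\rm near}|+r^{-2}|\partial^*\partial U|+\mathbf 1_{r\le2\ell}\,(\ell^{-2}\mathsf m+|\mathcal Q|).$$
We estimate $S^{\rm near}$ by Proposition 5.3 and Lemma 3.2, and $U$ by (4.1). With the weight $r^{3/4}$, each term in the second region gains at least $\ell^{-1/4}=\tau^{-\eta}$. Together with (6.8), this gives
$$\|r^{3/4}\partial^*P\Psi\|\lesssim\delta\tau^{-1/2-\eta+}.$$

*Step 4: Conclusion.* By (2.2) and (6.7), $\mathfrak a[\Psi](t_1)$ equals $\mu_p^ka(t_1)+\mathcal Q$ plus an exponentially weighted trace of $\partial^{\le1}\mathcal I$. These terms are controlled by (6.5) and (6.8).

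Lemma 4.2 and (6.7) therefore bound $r^{-3/4}\partial^{\le20}\partial_t^{k+k_1}\psi$ on $\{t\ge t_1-L,\ r\le\ell/2\}$. The same bound follows for the corresponding derivatives of $\Delta$, and then for those of $w$, by (6.1). Thus
$$\|\partial_t^{k+k_1}\mathbf q\|_\tau\lesssim\delta\tau^{-1/2-\eta+}.$$
By (6.4), $\|\mathbf q\|_\tau\lesssim\delta\tau^{-1/2+}$. Interpolation in $t$ proves the claim with $\gamma=\eta/(40(k+k_1))$. ∎

### 6.3. The elliptic estimate

**Proposition 6.3** (Control by the modulation parameters). *Let $R=\tau^{5\gamma}$. Then $\|h'\|_\tau\lesssim\delta\tau^{-1/2-\gamma}$, and*
$$\|\mathbf 1_{r\le8}\,w\|_\tau+\|\mathbf 1_{\rho\le R}\,\rho^{3/2}S\|_\tau\lesssim\|p'\|_\tau+\delta\tau^{-1/2-\gamma}.\tag{6.9}$$
*Together with (B1) and Proposition 5.3, this improves (B2).*

*Proof.* Call a function of $t$ *small* if its norm on $I_\tau$ is $O(\delta\tau^{-1/2-\gamma})$. Then $R^{-1/4}\mathsf m$, $R^3|\partial_t\mathbf q|$ and $\ell^{10}\mathcal Q$ are small.

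Add the second identities in (6.3) for the two ends, and average over $r\sim R$. This shows that $h'$ is small.

Next, evaluate (6.1) at $t=t_1$. There $\Delta=0$, and the $\xi$-component of $\Delta'$ vanishes. The operator $P-H$ consists of terms containing $\partial_t$. Since $t$ is harmonic on the moving catenoid, $P(\Delta_i\mathbf j_i)=O(|\Delta_i'||\nabla\mathbf j_i|+|\Delta_i''||\mathbf j_i|)$ at $t_1$. Hence, on $r\le4R$,
$$Hw_{\rm ev}=O(r^{-1}|p'|)+\mathcal R_{\rm ev},\qquad Hw_{\rm odd}=\mathcal R_{\rm odd},$$
where $\|r^{1/4}\nabla^{\le4}\mathcal R\|_{L^2}$ is small in both cases.

Apply Lemma 4.3 to $w_{\rm ev}$ and $w_{\rm odd}$, cut off between $2R$ and $4R$. By (6.4), the cutoff errors are $O(R^{-1/2}\mathsf m)$ and $O(R^{-1/4}\mathsf m)$, up to small terms. We obtain $j\in\operatorname{span}(\nu_1,\nu_2,\nu_3,X\cdot\nu)$ with
$$\sum_{i\le2}\|r^{i-5/2}\nabla^i(w-j)\|_{L^2(r\le2R)}\lesssim|p'|+\text{small}.\tag{6.10}$$
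By interior regularity, the same bound holds in $C^2$ near the waist.

The perturbation $w$ changes neither the centroid nor the length of the waist. So the linearizations of these four functionals take the value $\mathcal Q$ on $w$. They are invertible on the span of the translations and the dilation. Therefore the coefficients of $j$ are also bounded by $C|p'|$ plus small terms, and (6.10) holds for $w$ itself.

Finally, (5.9) and (6.3) give
$$|S|\lesssim r^{-2}|\nabla^2w|+r^{-3}|\nabla w|+r^{-4}|w|+r^{-3}\log(2r)|p'|+\mathcal R'$$
for $6\le\rho\le R$, where $\|\rho^{3/2}\mathcal R'\|_{L^2}$ is small. For $\rho\le6$, the corresponding bound follows directly from (2.4) and (6.2), because $S$ vanishes for a uniformly moving catenoid. This proves (6.9). ∎

## 7. The equation of motion of the neck

Define
$$\mathcal E(t)=\int_0^t\frac{p'(t')}{1+t-t'}\,dt'.\tag{7.1}$$

**Proposition 7.1** (Smallness of the self-force). *We have $\|\mathcal E\|_\tau\lesssim\delta\tau^{-1/2}(\log\tau)^{-2}$. Consequently $\int_0^T|\mathcal E|\lesssim\delta/\log t_0$.*

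*Proof.* *Step 1: The self-field at the centre.* Let $\bar\Gamma(t)=\int\omega(x-\xi)\Gamma\,dx$. Subtracting the two identities (2.6) gives
$$\|\bar\Gamma\|_\tau\lesssim\|p'\|_\tau+\sum_\pm\|\mathbf 1_{\rho\le2}\,\partial F_\pm\|_\tau.$$
Sources before time $\tau/100$ contribute $O(\delta\tau^{-1+})$, by (4.3). Split the later sources at $\rho=c_0\tau^{5\gamma}$, with $c_0>0$ a small constant. For the inner part, use (4.2) and (6.9). For the outer part, use (4.1) and Proposition 5.3. With (B1), we get
$$\|\bar\Gamma\|_\tau\lesssim\delta\tau^{-1/2}(\log\tau)^{-2}.$$

*Step 2: The kernel.* By (5.1), $-\bar\Gamma$ is the integral of $p'(t')$ against
$$(\omega*\omega*G)\big(t-t',\xi(t)-\xi(t');p(t')\big).$$
Direct differentiation gives $G(t,0;p_*)=G_0/t$, with $G_0=\operatorname{diag}(1,-\frac12,-\frac12)$.

For $t'\ge\sqrt t$, assumption (B1) shows that the kernel equals
$$\frac{G_0+O(\delta/\log t)}{1+t-t'}+O\big((1+t-t')^{-2}\big).$$
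By Young's inequality and (B1), the two error terms obey the claimed bound.

The range $t'\le\sqrt t$ contributes, as in Lemma 5.1,
$$\partial\Pi_-\big(t,\xi(t);p(\sqrt t)\big)-\partial\Pi_-\big(t,\xi(t);p_*\big)+O(\delta t^{-3/2}).$$
Since $|\xi(t)|\lesssim\delta t/\log t$, this is $G_0(p(\sqrt t)-p_*)/t+O(\delta/(t\log^2t))$. Up to the same error, it equals $G_0$ times the corresponding part of (7.1).

Thus $\bar\Gamma+G_0\mathcal E$ obeys the claimed bound, and so does $\mathcal E$. The $L^1$ estimate follows because $\mathcal E=0$ for $t\le t_0-1$. ∎

**Proposition 7.2** (Inversion). *Assumption (B1) improves. If $T=\infty$, then $(p(t)-p_*)\log t\to\int_0^\infty\mathcal E$.*

*Proof.* The Laplace transform of $(1+t)^{-1}$ is
$$\Lambda(z)=\int_0^\infty\frac{e^{-\lambda}}{z+\lambda}\,d\lambda.$$
It has no zeros in $\mathbb C\setminus(-\infty,0]$. It behaves like $\log(1/z)$ at zero and like $1/z$ at infinity. Its boundary values are $\Lambda(-\lambda\pm i0)=-e^{-\lambda}(\operatorname{Ei}\lambda\pm i\pi)$, where $\operatorname{Ei}$ is the exponential integral. By Cauchy's formula, $(z\Lambda(z))^{-1}-1$ is the Laplace transform of
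$$K(t)=\int_0^\infty e^{-\lambda t}\frac{e^\lambda\,d\lambda}{\lambda\,((\operatorname{Ei}\lambda)^2+\pi^2)}.$$
Set $K=0$ for $t<0$. Then (7.1) is equivalent to
$$p-p_*=\mathcal E+K*\mathcal E.\tag{7.2}$$

On $t>0$, the function $K$ is bounded, positive and decreasing. Since $\operatorname{Ei}\lambda=\log\lambda+O(1)$ near zero, we have $K\log t\to1$ and $|K'|\lesssim1/(t\log^2t)$ as $t\to\infty$.

By (7.1) and (B1), $|\mathcal E(t)|\lesssim\delta t^{-1/2}$. Split the convolution in (7.2) at $t/2$ and use Proposition 7.1. This gives
$$|p(t)-p_*|\lesssim\frac{\delta}{\log t_0\,\log t}.$$
Dominated convergence gives the stated limit.

To estimate $p'$, let $D=\tau^\gamma$. By Proposition 6.2, $p'$ differs from $D^{-1}(p(t)-p(t-D))$ by $O(\delta\tau^{-1/2-\gamma})$ in $\|\cdot\|_\tau$. By (7.2), this difference quotient equals
$$D^{-1}\big(\mathcal E(t)-\mathcal E(t-D)\big)+K_D*\mathcal E,\qquad K_D(t)=D^{-1}\big(K(t)-K(t-D)\big).$$
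Monotonicity gives $\|K_D\|_{L^1}=2D^{-1}\int_0^DK\lesssim1/\log\tau$. Also $|K_D(t)|\lesssim1/(\tau\log^2\tau)$ for $t\ge\tau/4$. Therefore
$$\|p'\|_\tau\lesssim\delta\tau^{-1/2-\gamma}+\frac{\|\mathcal E\|_{L^2([\tau/4,\tau])}}{\log\tau}+\frac{\|\mathcal E\|_{L^1}}{\tau^{1/2}\log^2\tau}\lesssim\frac{1}{\log t_0}\cdot\frac{\delta}{\tau^{1/2}\log^2\tau}.$$
This improves (B1) when $t_0$ is large. ∎

## 8. The top-order energy estimate

**Proposition 8.1** (Polynomial growth at top order). *We have $\|\Phi\|_{C^1}\lesssim\delta$, and the $H^N$ norm in (B0) is $O(\tau^2)$. In particular, (B0) improves.*

*Proof.* The first bound follows from (B1), (B2), Lemma 3.2 and Proposition 5.2. Here we use $|h|\lesssim\delta$, which follows from Proposition 6.3.

*Step 1: The growth rate.* Cover $[t-1,t]\times\{|y|\le2t+2\}$ by unit cubes with bounded overlap. Put $\bar p(t)=\sup_{[t-2,t]}|p'|$ and
$$\mathsf c(t)=\bar p(t)+\max_{\text{cubes}}\Big(\sup\big(r^{-1}+|\partial^{\le1}\partial\bar\phi|\big)\cdot\sup|\partial_t\Phi|\Big).$$
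The difference $\bar v-v$ and all derivatives of $\bar v$ are $O(\bar p)$. We claim that
$$\int_{I_\tau}\mathsf c\,dt\lesssim\delta.\tag{8.1}$$
The term $\bar p$ is covered by (B1) and Proposition 6.2.

On the ends, $\bar\phi$ is obtained from $f(t,\bar\xi(t)+\cdot)$ by a time-independent change of graph. Hence
$$|\partial_t\Phi|\lesssim|\partial^{\le1}(\partial_t+\bar v\cdot\nabla)f|.$$
We consider three regions.

- In the wave zone, the product in $\mathsf c$ is $O(\bar p+\delta/t)$, by Proposition 5.2.
- In the interior with $\rho\ge R=\tau^{5\gamma}$, it is $\lesssim(\rho^{-1}+|\partial^{\le1}e|)(|\partial^{\le1}e|+\bar p)$. By (5.8) and (5.10), this is bounded by a multiple of
$$\bar p+(R^{-1/2}+t^{-2/5})\,\rho^{-1/2}|\partial^{\le1}e|+\delta^2/t.$$
Now use (5.6).
- For $\rho\le R$, including the neck, (6.3) and the definition of $w$ bound it by a multiple of $\bar p+|h'|+R^3|\partial_t\mathbf q|+|\mathcal Q|$. Now use Propositions 6.2 and 6.3.

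Suprema over unit time intervals cost one time derivative. This proves (8.1).

*Step 2: Commutation with $\partial_t$.* Let $q=r^{-2}\bar\phi$. Let $\tilde\nabla\bar\phi$ be the tangent vector to $\mathcal C$ with orthonormal components $(1-q)^{-1}\partial_y\bar\phi$ and $(1+q)^{-1}r^{-1}\partial_\theta\bar\phi$. The volume density of $M$ relative to $dt\,dA$ is
$$\mathcal L=(1-q^2)\Big(1+|\tilde\nabla\bar\phi|^2-\big(\partial_t\bar\phi+\bar v\cdot(\nu-\tilde\nabla\bar\phi)\big)^2\Big)^{1/2}.$$
Equation (1.1) is its Euler–Lagrange equation. We have $\bar v\cdot\nu=O(r^{-1})$ and $q=O(r^{-1}\Phi)$. So $\mathcal L$ is even in $\Phi$, up to terms with a factor $r^{-1}$. In particular,
$$\partial_\Phi^3\mathcal L=O(r^{-1}+|\partial\bar\phi|).$$

For $1\le n\le N$, write
$$\partial_t^n(\partial_\Phi\mathcal L)=\partial_\Phi^2\mathcal L\cdot\partial_t^n\Phi+\mathcal R_n.$$
Each term of $\mathcal R_n$ contains a derivative of $\bar v$ or at least two factors $\partial_t^i\Phi$ with $i\ge1$. Terms with no such factor of $\Phi$ are bounded. For the others, apply the Gagliardo–Nirenberg inequality to $\partial_t\Phi$. On each cube this gives
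$$\|\mathcal R_n\|_{H^1}\lesssim1+\mathsf c\,\|\Phi\|_{H^n}.$$

Thus $\partial_t^n\bar\phi$ solves the Euler–Lagrange equation of the quadratic form $\partial_\Phi^2\mathcal L$, with a source bounded by $|\partial^{\le1}\mathcal R_n|$. The canonical energy of this form is comparable to $\|\partial\partial_t^n\bar\phi\|^2$, up to $O(\|\partial_t^{n-1}\Phi\|^2)$. Its energy identity involves the coefficients only through $\partial_t(\partial_\Phi^2\mathcal L)=O(\mathsf c)$.

We apply this identity on $\{|y|\le2t\}$. Near the boundary, $M$ is the stationary catenoid, so all derivatives of $\Phi$ are bounded there. The boundary terms are therefore $O(t)$ per unit time.

*Step 3: Conclusion.* Let $\mathsf E_n(t)$ be the square of the norm in (B0), with $n$ in place of $N$. The equation expresses $\Delta_{\mathcal C}\bar\phi$ through $\partial_t^2\bar\phi$, lower-order terms, and second-order terms with coefficients $O(\delta)$. By elliptic regularity and Moser's inequality, $\mathsf E_n$ is controlled by the norms of $\partial\partial_t^i\bar\phi$ with $i\le n$, up to $C(\mathsf E_{n-1}+\delta\mathsf E_n+t^2)$.

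Average the energy inequality over a unit time interval and absorb the small terms. We obtain
$$\mathsf E_n(t)\lesssim t^2+\mathsf E_{n-1}(t)+\int_{t_0}^t\big(\mathsf c\,\mathsf E_n+t'\,\mathsf E_n^{1/2}\big)\,dt'.$$
We have $\mathsf E_0\lesssim t^2$. For any $\epsilon'>0$, also $t'\mathsf E_n^{1/2}\le\epsilon'\mathsf E_n/t'+t'^3/\epsilon'$. Choose $\epsilon'$ small in terms of $N$. Then (8.1), Grönwall's inequality and induction give $\mathsf E_n\lesssim t^4$ for all $n\le N$. ∎

## 9. Late-time asymptotics

We now prove Theorem 3.1.

### 9.1. Global existence

We have
$$a(t_0)=\mu b\langle Y_0,Y\rangle+O(\varepsilon+\delta^2),$$
and $\varepsilon\ll\delta t_0^{-3/4}$. So there is a compact interval of values of $b$ on which $|a(t_0)|\le\delta t_0^{-3/4}$, with the two opposite equalities at its endpoints. For these $b$, the local theory shows that (B0)–(B3) hold strictly at $T=t_0$.

Let $T(b)$ be the maximal time up to which (B0)–(B4) hold, and suppose that it is finite. Propositions 5.3, 6.3, 7.2 and 8.1 improve (B0)–(B3). The solution therefore extends past $T(b)$ with these bounds intact, and equality must hold in (B4) at $T(b)$. By Lemma 6.1,
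$$\frac d{dt}\big(t^{3/4}a\big)=\Big(\mu_p+\frac3{4t}\Big)t^{3/4}a+O(\delta^2).$$
Hence $t^{3/4}a$ crosses $\pm\delta$ transversally, the first time it reaches either value.

By continuous dependence, the set of $b$ that exit through $+\delta$ is relatively open, and so is the set that exit through $-\delta$. These sets are disjoint, and each contains an endpoint. By connectedness, some $b$ has $T(b)=\infty$.

For this $b$, solving the equation of Lemma 6.1 backwards from infinity gives $a(t_0)=O(\delta^2)$. Hence $b=O(\varepsilon)$.

### 9.2. Uniform convergence

We first show that $|F_\pm|\lesssim\delta t^{-1/30}$. For $\sigma\le t^{1/10}$, the kernel $E$ bounds $\Box^{-1}S_\sigma$ by $C\delta\sigma^{5/2}t^{-1/2}$. For larger $\sigma$, use (4.1) and the inequality
$$\|U\|_{L^\infty}\lesssim(\log t)^{1/2}\|\nabla U\|_{H^1},$$
valid for $U$ supported in $|x|\le t$. Summing proves the claim. Evaluating (2.4) at $x=\xi$ gives the same bound for $h$.

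Now integrate the first estimate in (5.2) outwards from the neck, and the first estimate in (5.3) inwards from $u=t_0/2$. We find
$$f_\pm=\pm c(x-\xi;p)+O(\delta/\log t)\quad\text{in the interior},$$
$$f_\pm=\pm c(x;p_*)+O(\delta/\log t)\quad\text{in the wave zone}.$$
Comparing the two at $|x|=t/2$ gives $|\alpha-1|\lesssim\delta/\log^2t$. Therefore $f_\pm=\pm c(x-\xi;p_*)+O(\delta/\log t)$ on the whole of both ends.

Derivatives of $f_\pm$ are covered by Proposition 5.2. The neck is covered by (B1), (B2) and Lemma 3.2. This proves (3.1). The surface is embedded because $\mathcal C$ has a uniform tubular neighbourhood.

### 9.3. The drift

By Proposition 7.2, the limit $\mathfrak L=\lim v(t)\log t$ exists. It remains to prove (3.2).

By (1.1), the flux of the gradient of $x_i$ through $M_t$ is conserved, since the stationary catenoid has no horizontal flux at infinity. This flux is the horizontal momentum $\mathbf P$. At the initial time,
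$$\mathbf P=\int_{\mathcal C}\phi_1\,(\nu_1,\nu_2)\,dA+O(\varepsilon^2).$$
On each end its density is $-\partial_tf\,\nabla f\,(1+Q(f,f))^{-1/2}\,dx$. We evaluate $\mathbf P$ as $t\to\infty$.

The neck contributes $o(1)$. In the interior, $\partial f=\pm\partial^\natural c+e$. On each end, the main term is
$$\int(v\cdot\nabla c)\,\nabla c\,dx+o(1)=\pi v\log t+o(1).$$
The other terms are bounded by $\int(\rho^{-1}|e|+|e|^2)\,dx$. By (4.1) and (4.3),
$$\|\partial F(t)\|_{L^2(u\sim U)}\lesssim\delta U^{-1/2+}.$$
Together with (2.5) and (5.2), this shows that those terms are $o(1)$.

In the wave zone, the density is $O(|\partial\phi_\pm|^2+t^{-1}|\partial\phi_\pm|)$. By (5.3) and the last display,
$$\|\partial\phi_\pm(t)\|_{L^2(u\sim U)}\lesssim\delta/\log U.$$
Summing over dyadic $U$, the wave zone contributes $O(\delta^2)+o(1)$.

We conclude that $\mathbf P=2\pi\mathfrak L+O(\delta^2)$, which is (3.2). Translating time by $t_0$ completes the proof of Theorem 3.1. Integrating $\xi'$ gives Theorem 1.1. ∎

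## References

- [Al] S. Alinhac, *The null condition for quasilinear wave equations in two space dimensions I*, Invent. Math. 145 (2001).
- [Br] S. Brendle, *Hypersurfaces in Minkowski space with vanishing mean curvature*, Comm. Pure Appl. Math. 55 (2002).
- [Ch] G. Chen, *Wave equations with moving potentials*, Comm. Math. Phys. 375 (2020).
- [CD] T. J. Christiansen and K. Datchev, *Low energy resolvent expansions in dimension two*, arXiv:2312.13446.
- [CDY] T. J. Christiansen, K. Datchev and M. Yang, *From resolvent expansions at zero to long time wave expansions*, arXiv:2408.03234.
- [Di] P. A. M. Dirac, *Classical theory of radiating electrons*, Proc. Roy. Soc. London A 167 (1938).
- [DKSW] R. Donninger, J. Krieger, J. Szeftel and W. Wong, *Codimension one stability of the catenoid under the vanishing mean curvature flow in Minkowski space*, Duke Math. J. 165 (2016).
- [Ga] O. Gautam, *Late-time tails for linear waves on radially symmetric stationary spacetimes of two space dimensions*, arXiv:2605.03220.
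- [Hö] L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.
- [KP] S. Klainerman and G. Ponce, *Global, small amplitude solutions to nonlinear evolution equations*, Comm. Pure Appl. Math. 36 (1983).
- [KL] J. Krieger and H. Lindblad, *On stability of the catenoid under vanishing mean curvature flow on Minkowski space*, arXiv:1308.6501.
- [Li] H. Lindblad, *A remark on global existence for small initial data of the minimal surface equation in Minkowskian space time*, Proc. Amer. Math. Soc. 132 (2004).
- [LM] R. Lockhart and R. McOwen, *Elliptic differential operators on noncompact manifolds*, Ann. Scuola Norm. Sup. Pisa 12 (1985).
- [LOS] J. Lührmann, S.-J. Oh and S. Shahshahani, *Stability of the catenoid for the hyperbolic vanishing mean curvature equation outside symmetry*, arXiv:2212.05620.
- [OS] S.-J. Oh and S. Shahshahani, *Stability of the 3-dimensional catenoid for the hyperbolic vanishing mean curvature equation*, arXiv:2409.05968.
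- [Ta] N. Tang, *Stability of the catenoid for the hyperbolic vanishing mean curvature equation in 4 spatial dimensions*, arXiv:2411.08366.
- [Va] B. R. Vainberg, *Asymptotic Methods in Equations of Mathematical Physics*, Gordon and Breach, 1989.
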